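# THE EXPONENTIAL RATE FOR COVERING A TORUS IN LINEAR TIME

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider simple random walk on $(\mathbb Z/N\mathbb Z)^d$, $d\ge2$. We show that for every $u>1$ it covers the torus by time $uN^d$ with probability $\exp\{-(I(u)+o(1))N^d\}$, and we give a variational formula for $I(u)$. Behind this lies a large deviation principle at speed $N^d$ for the empirical field of edge crossings, with an explicit rate function. When $d\ge3$, this rate function is the specific relative entropy with respect to random interlacements, and it vanishes exactly on mixtures of random interlacements. The lower bounds use tilted walks, as does X. Li's work on disconnection, but with a tilt that is random and varies on the lattice scale.

## 0 Introduction

How unlikely is it that a simple random walk visits all $N^d$ sites of a discrete torus within $uN^d$ steps? This probability is exponentially small in $N^d$ by [BGM], and finding its sharp rate of decay is singled out as a hard open problem in [LSX]. In this article we identify the rate for all $d\ge2$ and $u>1$, together with the volume-order cost of every other local statistic of the trace.

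We begin with the objects that enter the answer. Let $X$ be the discrete-time simple random walk on $\mathbb T_N=(\mathbb Z/N\mathbb Z)^d$ started at $0$. Let $P$ be its law and $C_N$ its cover time. Write $\mathcal E$ for the set of the $2d$ unit vectors and $\Omega=\{0,1,2,\dots\}^{\mathbb Z^d\times\mathcal E}$, with shifts $\theta_x$. For $k\in\Omega$, the entry $k(x,e)$ is thought of as a number of steps from $x$ to $x+e$. Set
$$\ell(x)=\sum_e k(x,e),\qquad q(x,x+e)=k(x,e)/\ell(x),\tag{0.1}$$
with $q(x,\cdot)=0$ if $\ell(x)=0$. We call $k$ *balanced* if $\ell(x)=\sum_ek(x-e,e)$ for all $x$. We need two non-negative functions on $\Omega$:
$$\psi(k)=-\log\Big((2d)^{-\ell(0)}\frac{\ell(0)!}{\prod_e k(0,e)!}\Big),\qquad \Lambda(k)=\sum_{n\ge1}\frac{q^n(0,0)}{n}.\tag{0.2}$$

Let $\mathcal P$ be the space of shift-invariant probability measures on $\Omega$, with the weak topology. Let $\mathcal B$ consist of those $\mu\in\mathcal P$ that are carried by balanced configurations and have finite density $\rho(\mu)=E_\mu[\ell(0)]$. Put $\mathcal B_u=\{\mu\in\mathcal B:\rho(\mu)\le u\}$. For $\mu\in\mathcal B$, with Shannon entropy per site $s(\mu)$, we define
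$$\mathcal I(\mu)=E_\mu[\psi+\Lambda]-s(\mu).\tag{0.3}$$

**Theorem 0.1.** *For $d\ge2$ and $u>1$,*
$$\lim_{N\to\infty}\frac1{N^d}\log P[C_N\le uN^d]=-I(u),\quad\text{where}\quad I(u)=\min\{\mathcal I(\mu):\mu\in\mathcal B_u,\ \mu[\ell(0)\ge1]=1\}.\tag{0.4}$$
*The function $I$ is convex and non-increasing, and $0<I(u)\le\log 2d$.*

This comes from a more general principle. Given times $t_N$, let $k_N\in\Omega$ be the periodic extension of the crossing numbers of the first $t_N$ steps of $X$, and let
$$\Xi_N=N^{-d}\sum_{x\in\mathbb T_N}\delta_{\theta_xk_N}\in\mathcal P.$$

**Theorem 0.2.** *Let $d\ge2$ and $t_N/N^d\to u\in(0,\infty)$. Then $\Xi_N$ satisfies a large deviation principle on $\mathcal P$ at speed $N^d$. The rate function $\mathcal I_u$ is good. It equals $\mathcal I$ on $\mathcal B_u$ and $+\infty$ elsewhere.*

When $d\ge3$, the walk at time $uN^d$ locally resembles random interlacements at level $u$, see [Sz1], [Wi]. Let $\mathbb P^v\in\mathcal B$ be the law of their crossing numbers at level $v\ge0$. Write $\mu_B$ for the marginal of $\mu$ on $B=\{0,\dots,L-1\}^d$, and $H(\cdot|\cdot)$ for relative entropy.

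**Theorem 0.3.** *Let $d\ge3$ and $\mu\in\mathcal B$. For every $v>0$,*
$$\mathcal I(\mu)=\lim_{L\to\infty}L^{-d}H(\mu_B\,|\,\mathbb P^v_B).\tag{0.5}$$
*Moreover, $\mathcal I(\mu)=0$ if and only if $\mu=\int\mathbb P^v\,\pi(dv)$ for some probability measure $\pi$ on $[0,\infty)$.*

Let us compare these statements with earlier work. The exponential upper bound for linear cover times holds on graphs of bounded degree [BGM], and even on all graphs [DK]. A lower bound $(2d)^{-N^d}$ follows by prescribing a Hamiltonian path. To our knowledge, the existence of the limit in (0.4) was not known in any dimension $d\ge2$. The estimates of [CGPV], [GH], [LSX] concern covering in a fixed fraction of the mean cover time, which is much longer than $N^d$.

Large deviations for local statistics of the walk and of interlacements have been studied at speed $N^{d-2}$, see [LS], [Sz2], [CN]. Those deviations are produced by modulating the level of the interlacements in space. Theorem 0.3 says that all other deviations of $\Xi_N$ have a cost of volume order, and Theorem 0.2 computes that cost. For the Gaussian free field, such a picture with two speeds goes back to [BD].

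We now comment on the proofs. The lower bounds use a change of measure, as does the bound of Li [Li] for disconnection. One builds a tilted walk whose trace has a prescribed local appearance, so that the rare event becomes typical, and one pays the relative entropy. In [Li] the walk jumps to $y$ with probability proportional to a slowly varying function $h(y)$. The cost is of order $N^{d-2}$, and the local picture is that of random interlacements. Such a tilt cannot cover the torus in linear time. Indeed, we shall see in Corollary 6.2 that every tilt of entropy $o(N^d)$ leaves a mixture of interlacements as its local picture.

Here we tilt with the random kernel $q$ of (0.1), where $k$ is sampled from $\mu$ independently in large cubes. (The choice $k(x,e)\propto h(x)h(x+e)$ would give back the jump probabilities of [Li].) At each site, the walk uses up a finite stack of arrows with composition $k(x,\cdot)$. The main difficulty is to turn the independent samples into a single trajectory. A cube may carry a current comparable to its volume, and we can afford only a small multiple of $N^d$ extra steps. We overcome this by sorting the cubes according to their currents and arranging them in nested layers.

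Several ingredients are classical.

- The enumeration of paths with given crossing numbers is the BEST theorem [AB], or Whittle's formula [Wh]. See also [LJ].
- The series $\Lambda$ is the one in Lyons' tree entropy [Ly].
- Nested layers, or laminates, come from compensated compactness [Ta].
- The upper bound follows the pattern familiar from Gibbs fields [FO], [Ge].
- Comparing excursions with a Poisson cloud is standard for interlacements, see [TW], [Li].

A specific entropy for loops and infinite paths also appears in work on the Bose gas [BK].

The article is organized as follows. Section 1 gathers facts about stacks, entropy and interlacements. Section 2 contains the flux estimates, which are used in Section 3 to construct the tilted walk. Section 4 gives the upper bound, and Section 5 the comparison with random interlacements. The theorems are assembled in Section 6. An estimate on excursions is deferred to the Appendix.

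Constants $c,C$ are positive, may change from line to line, and depend only on $d$ unless indicated otherwise.

## 1 Some useful facts

In this section we express the probability of given crossing numbers in terms of $\psi$ and $\Lambda$. We then record the properties of $\mathcal I$ and of random interlacements that are needed later.

For a finite set $D$, we denote by $k_D$ the restriction of $k$ to $D\times\mathcal E$, by $|k_D|$ the sum of its entries, and by $q_D$ the restriction of $q$ to $D\times D$. The inner boundary $\partial_iD$ is the set of sites of $D$ with a neighbour outside $D$.

A *stack* at $x$ is a finite sequence of arrows from $x$ to its neighbours. A family of stacks is *acyclic on $D$* if the last arrows of the non-empty stacks form no cycle inside $D$. Recording the successive exits from each site turns a path into a family of stacks. The path is determined by this family and its starting point. If the path ends at $y$, then the last arrows lead from every visited site to $y$, so the family is acyclic off $y$. The converse is the substance of the BEST theorem.

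**Lemma 1.1.** *On a finite directed graph, possibly with multiple edges, consider a family of stacks with balanced counts which is acyclic off a vertex $o$. It is the family of stacks of a closed path starting at $o$.*

*Proof.* Start at $o$ and follow the stacks as long as possible. By balance the path stops at $o$, and the unused arrows are balanced and do not touch $o$. If some stack is not exhausted, its last arrow is unused. It then points to a site other than $o$ whose stack is not exhausted either. Iterating, we find a cycle of last arrows off $o$, a contradiction. ∎

For finite $D$ in $\mathbb Z^d$ or $\mathbb T_N$, we introduce the weight
$$w_D(k)=(2d)^{-|k_D|}\,\#\{\text{acyclic families of stacks on }D\text{ with counts }k_D\}.\tag{1.1}$$

**Lemma 1.2.** *One has*
$$-\log w_D(k)=\sum_{x\in D}\psi(\theta_xk)+\sum_{n\ge1}\frac{\operatorname{tr}q_D^n}{n}.\tag{1.2}$$

*Proof.* There are $(2d)^{\ell(x)}e^{-\psi(\theta_xk)}$ stacks at $x$ with the given counts. If the stacks are chosen uniformly, their last arrows are independent with laws $q(x,\cdot)$. By inclusion–exclusion over collections of disjoint cycles, these arrows form no cycle in $D$ with probability $\det(\mathrm{Id}-q_D)$. For a substochastic matrix this determinant equals $\exp(-\sum_n\operatorname{tr}q_D^n/n)$, both sides being possibly zero. ∎

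We write $\operatorname{Ent}$ for Shannon entropy. For $\mu\in\mathcal B$, the law of $k(0,\cdot)$ has finite mean, hence finite entropy. As usual (see [Ge, Ch. 15]), $s$ is affine and
$$s(\mu)=\lim_L L^{-d}\operatorname{Ent}(\mu_B)=\inf_L L^{-d}\operatorname{Ent}(\mu_B).\tag{1.3}$$
On laws $\nu$ of $k_B$ with mean bounded by a given constant, $\operatorname{Ent}$ is upper semicontinuous. Indeed, for $\gamma_\varepsilon=e^{-\varepsilon|k_B|}/Z_\varepsilon$ one has
$$\operatorname{Ent}(\nu)=\varepsilon E_\nu|k_B|+\log Z_\varepsilon-H(\nu|\gamma_\varepsilon).$$
The first term is uniformly small with $\varepsilon$, and relative entropy is lower semicontinuous.

**Lemma 1.3.** *For $\mu\in\mathcal B$ put $\mathcal H_L(\mu)=E_\mu[\log(\mu_B(k_B)/w_B(k))]$. Then*
$$\mathcal H_L(\mu)\le L^d\mathcal I(\mu)\qquad\text{and}\qquad L^{-d}\mathcal H_L(\mu)\to\mathcal I(\mu).\tag{1.4}$$
*The function $\mathcal I$ is affine, and it is lower semicontinuous on the compact set $\mathcal B_u$.*

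*Proof.* We have $q_B^n(x,x)\le q^n(x,x)$, with equality when $x$ is at distance more than $n$ from $B^c$. Hence (1.4) follows from (1.2) and (1.3). Affinity is inherited from $s$.

The set $\mathcal B_u$ is tight, and it is closed by Fatou's lemma. Let $\Lambda_n$ be the $n$-th partial sum of $\Lambda$. Then
$$\mathcal I(\mu)=\sup_{n,L}\big\{E_\mu[\psi\wedge n+\Lambda_n]-L^{-d}\operatorname{Ent}(\mu_B)\big\}.\tag{1.5}$$
The function $\psi\wedge n+\Lambda_n$ is bounded and local, so each term is lower semicontinuous on $\mathcal B_u$. ∎

Two point masses will be useful. The empty configuration gives $\mu_\emptyset$, with $\rho=0$ and $\mathcal I=0$. The configuration $k(x,e)=1\{e=e_1\}$ gives $\mu_\to$, with $\rho=1$ and $\mathcal I=\log2d$.

We also use two standard entropy inequalities. For a probability measure $Q$ and an event $A$,
$$P[A]\ge e^{-H(Q|P)}\ \text{ if }Q[A]=1,\qquad\text{and}\qquad Q[A]\le\frac{H(Q|P)+\log2}{\log(1/P[A])}.\tag{1.6}$$

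For the rest of this section let $d\ge3$, and let $P_x$ be the law of the walk on $\mathbb Z^d$ started at $x$. For finite $K$, we write $H_K$, $\widetilde H_K$ and $T_K$ for the entrance, return and exit times. The equilibrium measure is $e_K(x)=P_x[\widetilde H_K=\infty]$, $x\in K$. Its mass is $\operatorname{cap}(K)$, and $\bar e_K$ is its normalization.

At level $v$, the number of interlacement trajectories meeting $K$ is Poisson with mean $v\operatorname{cap}(K)$. After entering $K$, they are independent walks with law $P_{\bar e_K}$ [Sz1]. In particular $\rho(\mathbb P^v)=v$, and $\mathbb P^v[\ell(0)=0]=e^{-v/g}$, where $g$ is the Green function at the origin.

One has $\operatorname{cap}(B)\le CL^{d-2}$. For $x\in\partial_iB$ and $y\notin B$ adjacent to $B$,
$$e_B(x)\ge c/L,\qquad P_y[H_B=\infty]\ge c/L,\qquad P_y[H_B<\infty,\,X_{H_B}=x]\ge cL^{-d}.\tag{1.7}$$
The first two bounds are the usual gambler's ruin estimates. For the third, the walk first reaches distance $CL$ without entering $B$, which has probability at least $c/L$. From there it enters $B$ at $x$ with probability at least $cL^{2-d}e_B(x)$, see [LL, Section 6.5].

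Finally, if $h$ is positive and harmonic in the ball of radius $L/3$ around $0$, then by [LL, Section 6.3]
$$c\le h(x)/h(0)\le C\quad\text{and}\quad|h(x)/h(0)-1|\le C|x|/L\qquad\text{for }|x|\le L/4.\tag{1.8}$$

## 2 Flux estimates

In this section we control the number of arrows that must be added to balance a patchwork of independent samples. Proposition 2.2 shows that each sample behaves like a constant current. Proposition 2.3 shows how to arrange different constant currents.

Write $\nabla_e\varphi(x)=\varphi(x+e)-\varphi(x)$. We call $\varphi$ *1-Lipschitz* if $|\nabla_e\varphi|\le1$ for all $e$. For counts $k$ on $\mathbb T_N$, define
$$\|k\|_*=\max_{\varphi\text{ 1-Lipschitz}}\ \sum_{x,e}k(x,e)\nabla_e\varphi(x).\tag{2.1}$$

**Lemma 2.1.** *There are non-negative integer counts $k'$ on $\mathbb T_N$, without directed cycles, such that $k+k'$ is balanced and $|k'|=\|k\|_*$.*

*Proof.* Let $b(x)=\sum_ek(x-e,e)-\ell(x)$, so that the sum in (2.1) equals $\sum_xb(x)\varphi(x)$. Match the units of $b^+$ with those of $b^-$ so as to minimize the total graph distance. By Kantorovich–Rubinstein duality and Birkhoff's theorem, the minimum is $\|k\|_*$. Let $k'$ count the steps of geodesics from the units of $b^+$ to their partners.

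Any $k''$ that balances $k$ satisfies $\sum b\varphi=-\sum k''\nabla\varphi\le|k''|$. Thus $k'$ has minimal size, and so it contains no cycle. ∎

For $\mu\in\mathcal B$, let $\bar k(e)$ be the conditional expectation of $k(0,e)$ given the invariant $\sigma$-algebra. The *current* is the integrable, shift-invariant random vector $J=\sum_e\bar k(e)\,e$. Denote by $\hat\varphi$ the multilinear interpolation of $\varphi$. For $j\in\mathbb R^d$ set
$$\Delta_L(k,j)=\sup_{\varphi\text{ 1-Lipschitz}}\Big|\sum_{x\in B,\,e}k(x,e)\nabla_e\varphi(x)-\int_{[0,L]^d}j\cdot\nabla\hat\varphi\Big|.\tag{2.2}$$
For fixed $j$ this depends only on $k_B$. It is $\sqrt d\,L^d$-Lipschitz in $j$.

**Proposition 2.2.** *For $\mu\in\mathcal B$ one has $E_\mu[\Delta_L(k,J)]=o(L^d)$.*

*Proof.* Uniformly in $\varphi$,
$$\sum_{x\in B}\nabla_e\varphi(x)=\int_{[0,L]^d}e\cdot\nabla\hat\varphi+O(L^{d-1}).$$
It therefore suffices to bound $\sup_\varphi|\sum_{x\in B,e}Y(x,e)\nabla_e\varphi(x)|$, where $Y(x,e)=k(x,e)-\bar k(e)$. The field $Y$ is balanced, and we may assume $\varphi(0)=0$.

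Take a smooth $\chi$ with values in $[0,1]$, compactly supported in $(0,1)^d$, with $\int\chi\ge1-\varepsilon$. Put $\chi_L=\chi(\cdot/L)$. Replacing $1_B$ by $\chi_L$ changes the supremum by at most $\sum_{x\in B,e}(1-\chi_L(x))|Y(x,e)|$. This has mean at most $(2\varepsilon+o(1))\rho(\mu)L^d$.

By balance, $\sum_{x,e}Y(x,e)\nabla_e(\chi_L\varphi)(x)=0$. Hence
$$\sum_{x,e}Y(x,e)\chi_L(x)\nabla_e\varphi(x)=-\sum_{x,e}Y(x,e)G_e(x),\qquad G_e(x)=\varphi(x+e)\nabla_e\chi_L(x).$$
For large $L$ the function $G_e$ is supported in $B$. It is bounded by $C_\chi$ and has Lipschitz constant $C_\chi/L$, uniformly in $\varphi$.

Split $B$ into cubes of a fixed side $r$ and a remainder of $O(rL^{d-1})$ sites, and replace $G_e$ by a constant on each small cube. This gives
$$\limsup_L L^{-d}E_\mu\Big[\sup_\varphi\Big|\sum_{x,e}Y(x,e)G_e(x)\Big|\Big]\le C_\chi\sum_eE_\mu\Big|r^{-d}\sum_{x\in\{0,\dots,r-1\}^d}Y(x,e)\Big|.$$
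The right-hand side tends to $0$ as $r\to\infty$, by the $L^1$ ergodic theorem. Letting $\varepsilon\to0$ finishes the proof. ∎

On $\mathbb T=\mathbb R^d/\mathbb Z^d$, let $\Pi$ be the orthogonal projection of $L^2(\mathbb T;\mathbb R^d)$ onto gradients of periodic functions. In Fourier terms,
$$\|\Pi V\|_2^2=\sum_{\xi\in\mathbb Z^d\setminus\{0\}}|\xi\cdot\hat V(\xi)|^2/|\xi|^2.$$

**Proposition 2.3.** *Let $d\ge2$ and $\delta>0$. Let $j_1,\dots,j_p\in\mathbb R^d$, and let $a_1,\dots,a_p>0$ have sum $1$. There is a partition of $\mathbb T$ into finite unions of polytopes $A_i$, with $|A_i|=a_i$, such that $V=\sum_ij_i1_{A_i}$ satisfies $\|\Pi V\|_2\le\delta$.*

*Proof.* We use induction on $p$, the case $p=1$ being trivial. Let $U$ be such a field for $j_2,\dots,j_p$ and the weights $a_i/(1-a_1)$, with $\|\Pi U\|_2\le\delta/4$. Let $\bar U$ be its mean, and put $U_0=U-\bar U$.

Since $d\ge2$, there is a non-zero $n\in\mathbb Z^d$ with $|n\cdot(j_1-\bar U)|\le\delta|n|/4$. Let $\chi$ be the indicator of $\{x:n\cdot x\bmod1\in[0,a_1)\}$. For an integer $m$ set
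$$V_m=\chi j_1+(1-\chi)U(m\,\cdot)=\bar U+\chi\,(j_1-\bar U)+(1-\chi)U_0(m\,\cdot).$$
The projection of the first term vanishes. That of the second has norm at most $\delta/4$, because $\hat\chi$ is supported on $\mathbb Zn$. For the third we claim that
$$\lim_{m\to\infty}\|\Pi[(1-\chi)U_0(m\,\cdot)]\|_2=\|1-\chi\|_2\,\|\Pi U_0\|_2\le\delta/4.$$

Suppose first that both factors are trigonometric polynomials. The frequencies $\xi+m\zeta$, with $\zeta\ne0$, are then distinct for large $m$, and their directions converge to $\zeta/|\zeta|$. This gives the claim. The general case follows by approximating in $L^2$ first $U_0$ and then $1-\chi$.

As $m\to\infty$, the volume of the region with label $i$ tends to $a_i$. We fix a large $m$ and relabel a polyhedral set of small volume to make the volumes exact. This changes $V_m$ by at most $\delta/4$ in $L^2$. ∎

## 3 The tilted walk

In this section we construct a tilted walk whose trace locally looks like a given $\mu\in\mathcal B$, and we bound its relative entropy. Throughout, $t_N/N^d\to u$, and $P$ is restricted to the first $t_N$ steps.

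**Proposition 3.1.** *Let $\mu\in\mathcal B$ satisfy $\rho(\mu)<u$ and $\mathcal I(\mu)<\infty$. Let $\mathcal O$ be a neighbourhood of $\mu$, and let $\varepsilon>0$. For large $N$ there is a law $\widetilde P_N$ on paths of length $t_N$ starting at $0$ such that*
$$\widetilde P_N[\Xi_N\in\mathcal O]=1\qquad\text{and}\qquad H(\widetilde P_N|P)\le(\mathcal I(\mu)+\varepsilon)N^d.\tag{3.1}$$
*If $\mu[\ell(0)\ge1]=1$, then in addition $\widetilde P_N[C_N\le t_N]=1$.*

*Proof.* We may assume that $\mathcal O$ is defined by finitely many local functions $f$ with $|f|\le1$, all depending on the sites of a finite set $W$. We fix a small $\delta>0$.

*Step 1: sampling the stacks.* Since $J$ is integrable and invariant, we can partition $\Omega$ into finitely many invariant sets of probabilities $a_i>0$, and choose vectors $j_i$, so that the conditional laws $\mu^i\in\mathcal B$ satisfy
$$\sum_ia_iE_{\mu^i}|J-j_i|\le\delta.$$
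By affinity, $\sum_ia_i\mathcal I(\mu^i)=\mathcal I(\mu)$, and each $\mathcal I(\mu^i)$ is finite. By Proposition 2.2 we can fix $L\ge1/\delta$ with
$$\sum_ia_iE_{\mu^i}[\Delta_L(k,j_i)]\le C\delta L^d.\tag{3.2}$$
Let $A_i$ and $V$ be given by Proposition 2.3.

Consider the cubes $B^z=Lz+B\subset\mathbb T_N$, for $z\in\{0,\dots,\lfloor N/L\rfloor-1\}^d$. Give $B^z$ the type $i(z)$ determined by $Lz/N\in A_{i(z)}$. As $N\to\infty$, the proportion of cubes of type $i$ tends to $a_i$. Moreover,
$$V_N=\sum_zj_{i(z)}1_{(Lz+[0,L)^d)/N}\longrightarrow V\quad\text{in }L^2(\mathbb T).\tag{3.3}$$

Independently for each $z$, sample counts $k^z$ on $B^z$ from $\mu^{i(z)}_B$. Then choose uniformly an acyclic family of stacks on $B^z$ with these counts. Such a family exists almost surely, because $\mathcal H_L(\mu^i)<\infty$ by (1.4). Sites outside the cubes receive empty stacks.

Call $\sigma$ the resulting family on $\mathbb T_N$, $k$ its counts, and $Q$ its law. By (1.1),
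$$Q(\sigma)=(2d)^{-|k|}\prod_z\frac{\mu_B^{i(z)}(k^z)}{w_B(k^z)}.\tag{3.4}$$

We now apply the law of large numbers to the cubes of each type. By (1.4), (3.2) and (3.4), the following four inequalities hold on an event $\mathcal G$ with $Q[\mathcal G]\to1$:
$$|k|\le(\rho(\mu)+\delta)N^d,\qquad Q(\sigma)\le(2d)^{-|k|}e^{(\mathcal I(\mu)+\delta)N^d},\tag{3.5}$$
$$\sum_z\Delta_L(k^z,j_{i(z)})\le C\delta N^d,\qquad\Big|N^{-d}\sum_{x\in\mathbb T_N}f(\theta_xk)-E_\mu f\Big|\le C_W\delta\ \text{ for each }f.\tag{3.6}$$
In the last one, the sites $x$ for which $x+W$ is not contained in a cube form a fraction at most $C_W\delta$.

For a 1-Lipschitz $\varphi$ on $\mathbb T_N$, the field $(\nabla\hat\varphi)(N\,\cdot)$ is a gradient on $\mathbb T$ of norm at most $\sqrt d$. Hence (2.2), (3.3) and (3.6) show that on $\mathcal G$, for large $N$,
$$\|k\|_*\le\sum_z\Delta_L(k^z,j_{i(z)})+\sqrt d\,N^d\|\Pi V_N\|_2\le C\delta N^d.\tag{3.7}$$

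*Step 2: making a single path.* Let $S$ consist of the inner boundaries of the cubes and of all sites outside the cubes. It contains $0$, it is connected because $d\ge2$, and $|S|\le C\delta N^d$. Fix a closed path $\Gamma$ from $0$, of length at most $2|S|$, whose range is $S$.

For $\sigma\in\mathcal G$, choose $k'$ as in Lemma 2.1. Form a new stack at each site $x$ by listing, in this order:

1. the arrows of $k'$ at $x$, in some fixed order;
2. the stack $\sigma(x)$;
3. the stack of $\Gamma$ at $x$.

The new family is balanced. We check that it is acyclic off $0$.

On $S$, the last arrows are those of $\Gamma$, and they lead to $0$. Next let $x\notin S$ with $\sigma(x)$ non-empty. Its last arrow is that of $\sigma(x)$, and it points to a site $y$ of the same cube. If $y\notin S$, then $k$ is balanced at $y$, so $\sigma(y)$ is non-empty as well. Since $\sigma$ is acyclic on the cube, the last arrows lead from $x$ to $S$. A cycle off $0$ could therefore use only arrows of $k'$, and $k'$ has no cycle.

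By Lemma 1.1, the new family belongs to a closed path $\Phi(\sigma)$ from $0$. By (3.5) and (3.7), its length satisfies, for small $\delta$ and large $N$,
$$|\Phi(\sigma)|\le|k|+C\delta N^d\le t_N.\tag{3.8}$$

One recovers $\sigma$ from $\Phi(\sigma)$ and the number of arrows of $k'$ at each site. Hence every path has at most
$$\binom{N^d+\lfloor C\delta N^d\rfloor}{N^d}\le e^{C\sqrt\delta N^d}\tag{3.9}$$
preimages in $\mathcal G$.

*Step 3: the law $\widetilde P_N$.* Sample $\sigma$ from $Q[\,\cdot\,|\mathcal G]$ and follow $\Phi(\sigma)$. For the remaining time up to $t_N$, run a simple random walk conditioned to stay in $[-R,R]^d$, where $R=\lfloor\sqrt N\rfloor$.

The function $\prod_i\cos(\pi x_i/(2R+2))$ is a positive Dirichlet eigenfunction of this box, and it is maximal at $0$. So the conditioning event has probability at least
$$\cos(\pi/(2R+2))^{t_N}=e^{-o(N^d)}.$$

The crossing numbers of the resulting path differ from $k$ at no more than $C\delta N^d$ sites. By (3.6), $\Xi_N\in\mathcal O$ once $\delta$ is small. If $\mu[\ell(0)\ge1]=1$, every site has a non-empty stack in $\sigma$ or lies in $S$, so $\Phi(\sigma)$ covers the torus.

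It remains to bound the entropy. Fix a path $\gamma$ of length $t_N$. Each $\sigma\in\mathcal G$ for which $\Phi(\sigma)$ is an initial segment of $\gamma$ contributes to $\widetilde P_N(\gamma)$ at most
$$2Q(\sigma)\,(2d)^{-(t_N-|\Phi(\sigma)|)}e^{o(N^d)}\le P(\gamma)\,e^{(\mathcal I(\mu)+C\delta+o(1))N^d},$$
by (3.5) and (3.8). By (3.9), there are at most $(t_N+1)e^{C\sqrt\delta N^d}$ such $\sigma$. Thus
$$\log\frac{d\widetilde P_N}{dP}\le(\mathcal I(\mu)+C\sqrt\delta+o(1))N^d,$$
and (3.1) follows for small $\delta$. ∎

## 4 The upper bound

In this section we show that no strategy is cheaper than the tilted walk.

**Proposition 4.1.** *Let $t_N/N^d\to u$. For every closed convex $\mathcal C\subset\mathcal P$,*
$$\limsup_{N\to\infty}N^{-d}\log P[\Xi_N\in\mathcal C]\le-\inf_{\mathcal C}\mathcal I_u.\tag{4.1}$$

*Proof.* We work along a subsequence that realizes the limsup, and we may assume the probabilities are positive. Let $Q_N=P[\,\cdot\,|\,\Xi_N\in\mathcal C]$, and let $p(k)=P[k_N=k]$. Then
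$$-\log P[\Xi_N\in\mathcal C]=E_{Q_N}[-\log p(k_N)]-\operatorname{Ent}(k_N),\tag{4.2}$$
where the entropy is computed under $Q_N$.

The measure $\mu^N=E_{Q_N}[\Xi_N]$ lies in $\mathcal C$ and has density $t_N/N^d$. Under it, balance fails at the origin with probability at most $2N^{-d}$. Along a further subsequence, $\mu^N$ therefore converges to some $\mu\in\mathcal C\cap\mathcal B_u$.

The counts $k$ determine the endpoint $y$ of the path, and the stacks of the path are acyclic on $D=\mathbb T_N\setminus\{y\}$. Hence $p(k)\le w_D(k)e^{-\psi(\theta_yk)}$. In (1.2) we keep the first $n$ terms of the series. Removing $y$ affects these terms only at sites within distance $n$ of $y$. For large $N$ we obtain
$$E_{Q_N}[-\log p(k_N)]\ge N^dE_{\mu^N}[\psi\wedge n+\Lambda_n]-C_n.\tag{4.3}$$

The translates of $B$ cover each site of $\mathbb T_N$ exactly $L^d$ times. Shearer's inequality [CGFS] and the concavity of entropy give
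$$L^d\operatorname{Ent}(k_N)\le\sum_{x\in\mathbb T_N}\operatorname{Ent}\big((k_N)_{x+B}\big)\le N^d\operatorname{Ent}(\mu^N_B).\tag{4.4}$$

We insert (4.3) and (4.4) in (4.2) and use the upper semicontinuity of $\operatorname{Ent}$. The left-hand side of (4.1) is then at most
$$-E_\mu[\psi\wedge n+\Lambda_n]+L^{-d}\operatorname{Ent}(\mu_B).$$
By (1.5), optimizing over $n$ and $L$ gives $-\mathcal I(\mu)$. ∎

## 5 Comparison with random interlacements

In this section $d\ge3$. We first compare the weight $w_B$ with the law of random interlacements in $B$. We then show that $\Xi_N$ stays close to mixtures of interlacements, except with exponentially small probability.

An *excursion* in a cube is a path that starts on its inner boundary and ends with its first step out of the cube. For balanced $k$, the number of entrances at $x\in B$ is
$$\ell(x)-\sum_{e:\,x-e\in B}k(x-e,e).$$
It is determined by $k_B$, and it vanishes off $\partial_iB$. Let $F$ be the total number of entrances, which is also the number of exits. For $\mu\in\mathcal B$,
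$$E_\mu[F]\le C\rho(\mu)L^{d-1}.\tag{5.1}$$

**Proposition 5.1.** *For balanced $k$ and $v\ge0$,*
$$(v\wedge1)\,e^{-v\operatorname{cap}(B)}(cL^{-d})^{F+1}\,w_B(k)\le\mathbb P^v_B(k_B)\le L^{dF}w_B(k).\tag{5.2}$$

*Proof.* Suppose $F=0$. If $k_B\neq0$, all three terms vanish. If $k_B=0$, then $w_B=1$ and $\mathbb P_B^v(0)=e^{-v\operatorname{cap}(B)}$. So we may assume $F\ge1$.

Order the entrance points, with multiplicity, as $x_1,\dots,x_F$. Collapse $B^c$ to one vertex whose stack points to $x_1,\dots,x_F$. Lemma 1.1 then gives a bijection between acyclic families on $B$ with counts $k_B$, and sequences of excursions from $x_1,\dots,x_F$ with total counts $k_B$. Hence, for every ordering, $w_B(k)$ is the sum of $\prod_i(2d)^{-|\gamma_i|}$ over these sequences $(\gamma_1,\dots,\gamma_F)$.

List the excursions of the interlacements in $B$, trajectory after trajectory. By the strong Markov property, a given list occurs with probability at most $\prod_i(2d)^{-|\gamma_i|}$. There are at most $L^{dF}$ orderings of the entrance points, which proves the upper bound.

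For the lower bound, fix one ordering. Require that exactly one trajectory meets $B$, and that it enters at $x_1$. This has probability $v\,e_B(x_1)e^{-v\operatorname{cap}(B)}$. Require further that it performs $\gamma_1,\dots,\gamma_F$ in turn and then escapes. By (1.7), each of the $F-1$ prescribed re-entrances, and the final escape, has probability at least $cL^{-d}$. Summing over the sequences proves the lower bound. ∎

Now let $L$ be odd, and let $B'$ be the translate of $B$ centred at $0$. For $x\in\partial_iB'$ and an arrow $y$ leaving $B'$, let $P_{x,y}$ be the law of the excursion from $x$ conditioned to end with $y$. For a non-empty finite $K$, let $\nu_K$ be the law under $P_{\bar e_K}$ of the crossing numbers on $K\times\mathcal E$.

**Lemma 5.2.** *Fix $K$. As $L\to\infty$, uniformly in $x$ and $y$, one has $P_{x,y}[H_K<T_{B'}]\to0$. Moreover, conditionally on $H_K<T_{B'}$, the law of the crossing numbers on $K\times\mathcal E$ converges to $\nu_K$ in total variation, again uniformly.*

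The proof uses standard potential theory and is given in the Appendix.

**Proposition 5.3.** *Let $f$ be a function of $k_K$ with $|f|\le1$, which vanishes when $|k_K|>m$. Put $f^*=\sup_{v\ge0}\mathbb E^v[f]$. Let $\varepsilon>0$ and $t_N/N^d\to u$. There is an $L$ such that, along multiples $N$ of $L$,*
$$\limsup N^{-d}\log P\big[E_{\Xi_N}[f]>f^*+3\varepsilon\big]<0.\tag{5.3}$$

*Proof.* Let $\eta_L\to0$ bound both errors in Lemma 5.2. Consider any finite family of independent excursions in $B'$ with laws of the form $P_{x,y}$.

The number $n$ of these that hit $K$ is a sum of independent Bernoulli variables with parameters at most $\eta_L$. By [BH], its law is within total variation distance $\eta_L$ of a Poisson law. Given which excursions hit $K$, and if $n\le m$, their total counts on $K$ have a law within distance $m\eta_L$ of the convolution $\nu_K^{*n}$. If $n>m$, then $f$ vanishes under both laws.

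A Poisson mixture of the $\nu_K^{*n}$ is $\mathbb P^v_K$ for some $v\ge0$. Therefore
$$E[f(\text{total counts})]\le f^*+2(m+1)\eta_L\le f^*+\varepsilon\tag{5.4}$$
for a large $L$, which we now fix.

Tile $\mathbb T_N$ by $M=(N/L)^d$ translates of $B'$. The arrows crossing between cubes cut the walk into successive pieces. Given the sequence of these arrows, the pieces are independent. Except for the first one, they have laws of the form $P_{x,y}$.

For fixed $r$, let $S_r$ be the sum over the cubes of $f$, evaluated at the centre of the cube on the counts of the first $r$ pieces. Given the crossing arrows, $S_r$ is a sum of $M$ independent variables in $[-1,1]$. By (5.4), its conditional mean is at most $(f^*+\varepsilon)M+2$. By Hoeffding's inequality, $S_r$ exceeds this mean by $\varepsilon M$ with probability at most $e^{-\varepsilon^2M/2}$.

The corresponding sum for $k_N$ differs by at most $2$ from $S_r$, for some $r\le t_N$. Finally, $E_{\Xi_N}[f]$ is the average of this sum, divided by $M$, over the $L^d$ positions of the tiling. For large $N$, the probability in (5.3) is thus at most $L^d(t_N+1)e^{-\varepsilon^2M/2}$. ∎

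## 6 Denouement

We now combine Propositions 3.1, 4.1, 5.1 and 5.3.

*Proof of Theorem 0.2.* By Lemma 1.3, $\mathcal I_u$ has compact level sets. For large $N$, $\Xi_N$ lies in the compact set $\{\mu\in\mathcal P:E_\mu[\ell(0)]\le u+1\}$. Every point of $\mathcal P$ has a base of closed convex neighbourhoods. So Proposition 4.1, lower semicontinuity and a finite covering give the upper bound for all closed sets.

For the lower bound, let $\mathcal O$ be open and let $\mu\in\mathcal O$ satisfy $\mathcal I_u(\mu)<\infty$. For small $\alpha>0$, the measure $(1-\alpha)\mu+\alpha\mu_\emptyset$ lies in $\mathcal O$ and has density less than $u$. Its rate is $(1-\alpha)\mathcal I(\mu)$. Proposition 3.1 and (1.6), followed by $\alpha\to0$, give
$$\liminf_N N^{-d}\log P[\Xi_N\in\mathcal O]\ge-\mathcal I(\mu).$$
In particular, $\mathcal I\ge0$ on $\mathcal B$. ∎

*Proof of Theorem 0.3.* By (5.1) and (5.2), $H(\mu_B|\mathbb P_B^v)$ and $\mathcal H_L(\mu)$ are either both infinite or differ by $O(L^{d-1}\log L)$. Hence (0.5) follows from (1.4).

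If $\mu$ is a mixture of interlacements, integrating the upper bound in (5.2) gives $\mu_B(k_B)\le L^{dF}w_B(k)$. Then $\mathcal H_L(\mu)\le d\,E_\mu[F]\log L=o(L^d)$, so $\mathcal I(\mu)=0$.

Conversely, let $\mathcal I(\mu)=0$, and take $u>\rho(\mu)$. By the lower bound in Theorem 0.2, $\mu$ cannot belong to the open set that appears in (5.3). Hence $E_\mu[f]\le f^*$ for all $f$ as in Proposition 5.3.

For each value $\kappa$ of $k_K$, the function $v\mapsto\mathbb P^v_K(\kappa)$ extends continuously to $[0,\infty]$, with value $0$ at $\infty$. By finite-dimensional separation, there is a probability measure $\pi_{K,m}$ on $[0,\infty]$ with
$$\mu_K(\kappa)=\int\mathbb P^v_K(\kappa)\,\pi_{K,m}(dv)\qquad\text{whenever }|\kappa|\le m.$$
A weak limit point $\pi_K$ as $m\to\infty$ satisfies this identity for all $\kappa$. Summing over $\kappa$ shows that $\pi_K(\{\infty\})=0$. Thus $\pi_K$ also represents $\mu_{K'}$ for every $K'\subset K$.

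Let $\pi$ be a weak limit point of $\pi_K$ as $K\uparrow\mathbb Z^d$. It represents all finite marginals of $\mu$, and again it does not charge $\infty$. ∎

*Proof of Theorem 0.1.* The set $\mathcal C=\{\mu\in\mathcal P:\mu[\ell(0)\ge1]=1\}$ is closed and convex, and it contains $\mu_\to$. By Lemma 1.3, the minimum in (0.4) is attained, it is at most $\log2d$, and it is convex and non-increasing in $u$.

With $t_N=\lfloor uN^d\rfloor+1$, the event $\{C_N\le uN^d\}$ implies $\Xi_N\in\mathcal C$. Proposition 4.1 then gives the upper bound.

For the lower bound, let $\mu$ be a minimizer. The measure $(1-\alpha)\mu+\alpha\mu_\to$ belongs to $\mathcal C$, and its density is less than $u$ because $u>1$. Apply Proposition 3.1 to it with $t_N=\lfloor uN^d\rfloor$. By (1.6),
$$\liminf_N N^{-d}\log P[C_N\le uN^d]\ge-(1-\alpha)I(u)-\alpha\log2d.$$
Letting $\alpha\to0$ proves (0.4).

When $d\ge3$, $I(u)>0$ by Theorem 0.3, because a mixture of interlacements leaves the origin vacant with positive probability. When $d=2$, positivity follows from the theorem of [BGM]: on an $n$-vertex graph of bounded degree, the probability of covering within $un$ steps is at most $e^{-cn}$, with $c$ depending only on $u$ and the degree bound. ∎

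We record two further consequences. The first is a torus counterpart of the upper tail estimate of [HK] for the range.

**Corollary 6.1.** *Let $d\ge2$, $t_N/N^d\to u$ and $0<a<u\wedge1$. Then*
$$\lim_N N^{-d}\log P\big[|X_{[0,t_N)}|\ge aN^d\big]=-\min\{\mathcal I(\mu):\mu\in\mathcal B_u,\ \mu[\ell(0)\ge1]\ge a\}.$$
*For $d\ge3$, the minimum is positive if and only if $a>1-e^{-u/g}$.*

*Proof.* We apply Theorem 0.2. For the lower bound, the constraint is made strict by mixing a minimizer with a small multiple of $b\mu_\to+(1-b)\mu_\emptyset$, where $a<b<u\wedge1$. The last claim follows from Theorem 0.3 and the concavity of $v\mapsto1-e^{-v/g}$. ∎

**Corollary 6.2.** *Let $d\ge3$ and $t_N/N^d\to u$. Let $Q_N$ be any laws on paths of length $t_N$ with $H(Q_N|P)=o(N^d)$. Then, in $Q_N$-probability, $\Xi_N$ approaches the set*
$$\Big\{\int\mathbb P^v\,\pi(dv):\ \int v\,\pi(dv)\le u\Big\}.$$
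*This applies in particular to the walk conditioned on any event of probability $e^{-o(N^d)}$ that depends on its first $t_N$ steps.*

*Proof.* By Theorem 0.3, this set is the zero set of the good rate function $\mathcal I_u$. The probability under $P$ that $\Xi_N$ lies outside a given open neighbourhood of it is therefore exponentially small in $N^d$. We conclude by the second inequality in (1.6). ∎

**Remark 6.3.** 1) Formula (0.4) is variational, and we do not expect a closed form. By Lemma 1.3, $I(u)$ converges as $u\downarrow1$ to $\log2d-\max s(\mu)$. Here the maximum runs over stationary random partitions of $\mathbb Z^d$ into oriented bi-infinite self-avoiding paths. Our construction adds steps, so it does not treat exactly Hamiltonian paths.

2) By Proposition 4.1 and (0.4), conditionally on $\{C_N\le uN^d\}$ the empirical field concentrates near the minimizers in (0.4). We do not know whether the minimizer is unique. It would be interesting to decide this, and to know whether $I$ is analytic on $(1,\infty)$.

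## A Appendix

*Proof of Lemma 5.2.* Constants may depend on $K$, and all errors are uniform in $x$ and $y$. Let $h(w)$ be the probability that the walk from $w$ leaves $B'$ through $y$. Then $P_{x,y}$ is the $h$-transform of the walk, and (1.8) applies to $h$.

Let $U$ be the ball of radius $L/4$ around $0$. By the strong Markov property at $H_U$ and by (1.8),
$$h(x)\ge c\,P_x[H_U<T_{B'}]\,h(0),$$
$$P_x[H_K<T_{B'},\text{ exit through }y]\le CL^{2-d}\,P_x[H_U<T_{B'}]\,h(0).$$
Thus $P_{x,y}[H_K<T_{B'}]\le CL^{2-d}$, which is the first claim.

Let $G$ be the Green function of the walk killed on leaving $B'$. For $z\in K$, we reverse paths and apply (1.8) to $G(\cdot,x)$. This gives
$$P_x[H_K<T_{B'},\,X_{H_K}=z]=G(z,x)-E_z\big[G(X_{\widetilde H_K},x);\,\widetilde H_K<T_{B'}\big]=G(0,x)\,(e_K(z)+o(1)).$$
Since $h/h(0)\to1$ on $K$, the entrance distribution in $K$ under $P_{x,y}[\,\cdot\,|H_K<T_{B'}]$ converges to $\bar e_K$.

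After entering at $z$, follow the path until it leaves the ball of radius $\sqrt L$. By (1.8), the law of this portion has density $1+o(1)$ with respect to that of simple random walk from $z$. From the exit point, the probability of returning to $K$ is at most $CL^{(2-d)/2}$. This holds for simple random walk and, by (1.8), for its $h$-transform. The second claim follows. ∎
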